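# Every Bruhat interval has a convex model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gao and Gui proved that a Bruhat interval which is a lattice is the face lattice of a convex polytope. We give a construction that needs no lattice hypothesis and that proves more when the hypothesis holds. For every interval $[x,y]$ in every Coxeter group, we construct an explicit piecewise linear homeomorphism from its order complex onto a convex polytope $Q$, carrying each subinterval onto a union of faces. The volume of $Q$ is the Postnikov–Stanley polynomial of $[x,y]$. If $[x,y]$ is a lattice, the face lattice of $Q$ is the poset of all subintervals of $[x,y]$. Such a realization was known for finite Weyl groups. The Gao–Gui theorem follows by taking a vertex figure.

## 1. Introduction

Let $(W,S)$ be a Coxeter system, let $x<y$ in Bruhat order, and put $n=\ell(x,y)=\ell(y)-\ell(x)$. We may assume that $S$ is finite. Write $\operatorname{Int}[x,y]$ for the poset of subintervals of $[x,y]$, including $\varnothing$. Write $\Delta P$ for the geometric realization of the order complex of a poset $P$.

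### Previous results

* **Lattice intervals.** Gao and Gui [GG, Theorem 1.1] proved that if $[x,y]$ is a lattice, then it is the face lattice of an $(n-1)$-polytope.

* **Lattice intervals in finite Weyl groups.** Here $\operatorname{Int}[x,y]$ is the face lattice of an $n$-polytope, the moment polytope of a toric Richardson variety. This is due to Gorsky, Kim and Sherman-Bennett [GKS] in type $A$, and to Bossinger, Gorsky and Simental [BGS] in general. It is a strictly stronger property, since Dobbins [Do] found a polytope whose face lattice has a non-polytopal interval poset. Li [Li] extended a companion result of [BGS], on subword complexes, to all Coxeter groups.

* **General intervals.** Every interval is the face poset of a regular CW ball [Bj]. For Weyl groups of Kac–Moody groups, total positivity realizes these balls semialgebraically [He, BH]. For Weyl groups, the string polytopes [L2, BZ] are convex models of lower intervals. A general interval appears in them only as a union of faces [MG]. Biane, Bougerol and O'Connell [BBO2] extended string polytopes to finite Coxeter groups and left the infinite case open.

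### New results

Let $V$ be the real vector space with basis $\{\omega_s,\alpha_s:s\in S\}$. Define $h_s\in V^*$ by
$$h_s(\omega_{s'})=\delta_{ss'},\qquad h_s(\alpha_{s'})=A_{ss'}:=-2\cos(\pi/m_{ss'}).$$
Then $W$ acts on $V$ by $sv=v-h_s(v)\alpha_s$. Let $\Lambda=\{\sum_s\lambda_s\omega_s:\text{all }\lambda_s>0\}$.

The *root* of a cover $w'\lessdot w$ is the positive root $\beta$ of the reflection $ww'^{-1}$. For $\lambda\in\Lambda$ we have
$$w'\lambda-w\lambda=b\,\beta, \tag{1}$$
where the *Chevalley multiplicity* $b$ is positive and linear in $\lambda$. For a maximal chain $C$ of $[x,y]$, let $b(C)$ be the product of its multiplicities. The Postnikov–Stanley polynomial [PS] is
$$D_{x,y}(\lambda)=\frac1{n!}\sum_C b(C).$$
Let $\nu_\lambda$ be the measure on $\Delta[x,y]$ that is uniform of mass $b(C)/n!$ on each maximal simplex $C$.

**Theorem A.** *Let $x<y$ in any Coxeter group, and fix a reduced word for $y$. For each $\lambda\in\Lambda$, the piecewise linear embedding $\Psi:\Delta[x,y]\to\mathbb R^n$ of Section 2 has the following properties.*

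1. *Its image $Q=Q_\lambda$ is a convex $n$-polytope.*
2. *For each subinterval $[u,v]$, the ball $Q[u,v]:=\Psi(\Delta[u,v])$ is a union of faces of $Q$.*
3. *Let $L$ be the vertex figure of $Q$ at the vertex $Q[x,x]$. Radial projection gives a homeomorphism $\Delta(x,y]\to L$ that carries each ball $\Delta(x,z]$ onto a union $L_z$ of faces of $L$.*
4. *The map $\Psi$ carries $\nu_\lambda$ to Lebesgue measure on $Q$, so $\operatorname{vol}Q_\lambda=D_{x,y}(\lambda)$. The weight map $\sum c_w w\mapsto\sum c_w\,w\lambda$ becomes affine on $Q$. Moreover $Q_\lambda+Q_{\lambda'}\subseteq Q_{\lambda+\lambda'}$.*

A *long edge* is a pair $u<v$ such that $vu^{-1}$ is a reflection and $\ell(u,v)\ge3$. Put $L_x=\varnothing$.

**Theorem B.** *In any Coxeter group, the following are equivalent.*

1. *$[x,y]$ is a lattice.*
2. *$[x,y]$ contains no long edge.*
3. *The map $[u,v]\mapsto Q[u,v]$, $\varnothing\mapsto\varnothing$, is an isomorphism from $\operatorname{Int}[x,y]$ to the face lattice of $Q$.*
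4. *The map $z\mapsto L_z$ is an isomorphism from $[x,y]$ to the face lattice of $L$.*

The implication (1)⇒(4) recovers the Gao–Gui theorem, which we do not use. The implication (1)⇒(3) strengthens it, and extends the realization theorem of [GKS, BGS] to infinite and noncrystallographic groups. Theorem A covers all intervals. Unions of faces are unavoidable there, since the faces of a polytope form a lattice.

Bruhat spheres are PL [R], so *some* polytopal subdivision exists for abstract reasons. The content of Theorem A is that one explicit, measure-preserving map is always onto a convex set, with no subdivision in the lattice case. For example, it has the following consequence, which for finite Weyl groups comes from algebraic geometry (compare [O]).

**Corollary C.** *For every Bruhat interval, $D_{x,y}^{1/n}$ is concave on $\Lambda$. The image of $\nu_\lambda$ under the weight map has a log-concave density on $\operatorname{conv}\{w\lambda:w\in[x,y]\}$.*

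*Proof.* Both claims follow from Theorem A(1),(4) and the Brunn–Minkowski inequality. Apply it to $Q_\lambda+Q_{\lambda'}$ for the first claim, and to the fibers of the weight map on $Q$ for the second. ∎

**Sources of the method.** We use a two-sided version of Littelmann's paths [L1]. Pitman transforms, their inverses and their smooth analogues come from [BBO1, BBO2]. The Wronskian identity (9) is of the kind used in [MV], and is a form of the minor identity of [FZ]. Unfolding goes back to Lusztig [Lu]; see also [BBO2, EH].

### Standard facts

For a fixed $s\in S$, call $w$ *low* if $sw>w$ and *high* otherwise. Let $w^-$ and $w^+$ be the low and high elements of $\{w,sw\}$. We use the following facts [BB, Chapters 2 and 4].

* $h_s(w\lambda)$ is positive if $w$ is low and negative if $w$ is high. In particular, $w\lambda$ determines $w$.
* The maps $w\mapsto w^\pm$ preserve order (the lifting property). So if $w'\lessdot w$ with $w'$ low and $w$ high, then $w'=sw$.
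* For $u<v$, the complex $\Delta(u,v)$ is a sphere of dimension $\ell(u,v)-2$ (Björner–Wachs). Hence $\Delta[u,v]$ is a ball of dimension $\ell(u,v)$. Its interior consists of the points whose support contains both $u$ and $v$.

Let $\kappa_s(v)$ be the coefficient of $\alpha_s$ in $v\in V$, and put $\operatorname{ht}=\sum_s\kappa_s$.

## 2. Coordinates on the order complex

In this section we allow $x=y$. Fix $\lambda\in\Lambda$.

Let $\mathcal P(x,y)$ be the set of continuous piecewise affine paths $\gamma:\mathbb R\to V$ such that $\gamma(t)=t\,y\lambda$ for $t\ll0$, and whose successive velocities are $w\lambda$ for $w$ in a decreasing chain from $y$ to $x$. We call $w$ the *direction* of the corresponding piece. A time at which the direction changes is a *break*.

Let $C=(y=w_0\gtrdot\dots\gtrdot w_n=x)$ be a maximal chain, with roots $\beta_i$ and multiplicities $b_i$. The *cone of $C$* consists of the paths
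$$\gamma(t)=t\,y\lambda+\sum_{i=1}^n\max(t-t_i,0)\,b_i\beta_i,\qquad t_1\le\dots\le t_n. \tag{2}$$
These cones cover $\mathcal P(x,y)$. Put $\xi_i=b_it_i$. On the piece with direction $w_i$,
$$\gamma(t)=t\,w_i\lambda+p_i,\qquad p_i=-\sum_{k\le i}\xi_k\beta_k. \tag{3}$$

We identify $\Delta[x,y]$ with the set of paths whose breaks all lie in $[0,1]$. The barycentric coordinate at $w$ is the time spent in direction $w$ during $[0,1]$.

### One Pitman transform

Fix $s$ with $sy<y$. Write $h=h_s$, $\alpha=\alpha_s$, $x'=x^-$ and $y'=sy$. For $\gamma\in\mathcal P(x,y)$ put
$$f=h\circ\gamma,\qquad m(t)=\inf_{r\le t}f(r),\qquad P_s\gamma=\gamma-m\alpha,\qquad a=-\inf_{\mathbb R}f.$$

**Lemma 1.** *The map $\gamma\mapsto(P_s\gamma,a)$ is a bijection from $\mathcal P(x,y)$ onto $\mathcal P(x',y')\times\mathbb R$ if $x$ is low, and onto $\mathcal P(x',y')\times\{+\infty\}$ if $x$ is high. Its inverse is*
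$$(\eta,a)\mapsto\eta-M\alpha,\qquad M(t)=\min\Big(a,\ \inf_{r\ge t}h(\eta(r))\Big).$$

*Proof.* *The forward map is well defined.* The function $m$ is continuous, piecewise affine and nonincreasing. Where it strictly decreases, $m=f$ and $P_s\gamma=s\gamma$, so a direction $w$ is replaced by $w^-$. Where $m$ is constant, directions are unchanged.

The new directions weakly decrease within intervals of either kind. At a transition, let $w\ge w'$ be the old directions before and after it. If $m$ becomes constant, then $w'$ is low, so $w^-\ge w'$. If $m$ starts to decrease, then $w\ge w'^-$.

For $t\ll0$ we have $P_s\gamma(t)=t\,y'\lambda$. For $t\gg0$, the function $m$ is constant if $x$ is low and equals $f$ if $x$ is high. Thus $P_s\gamma\in\mathcal P(x',y')$, and $a$ is finite exactly when $x$ is low.

*The backward map is well defined.* Put $g=h\circ\eta$. Since $x'$ and $y'$ are low, $g(t)\to\pm\infty$ as $t\to\pm\infty$. Where $M$ strictly increases, $M=g$ and $w$ is replaced by $w^+$. Elsewhere directions are unchanged.

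If $M$ becomes constant, then $w^+\ge w'$. If $M$ starts to increase, then $g$ was decreasing just before, so $w=w^+\ge w'^+$. For $t\ll0$ the new path is $t\,y\lambda$. Its last direction is $x'$ if $a<\infty$, and $sx'$ otherwise. So it lies in $\mathcal P(x,y)$.

*The maps are inverse.* Let $\eta=P_s\gamma$. Then $g=f-2m\ge-m$ and $a\ge-m$, so $M(t)\ge-m(t)$. If $f(r)=m(t)$ for some $r\ge t$, the first such $r$ has $g(r)=-m(t)$. Otherwise $a=-m(t)$. Hence $M=-m$.

Conversely, let $\gamma=\eta-M\alpha$. Then $f=g-2M\ge-M$, so $m(t)\ge-M(t)$. The least $r$ with $M(r)=M(t)$ satisfies $g(r)=M(r)$, so $f(r)=-M(t)$. Hence $m=-M$, and $-\inf f=\lim_{t\to\infty}M(t)=a$. ∎

A *plateau* is a maximal nondegenerate interval on which $m$ is constant. The value of $m$ there is its *level*. Call the path (2) *generic* if the numbers $f(t_1),\dots,f(t_n)$ are distinct. This excludes finitely many hyperplanes, because all slopes of $f$ are nonzero.

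For generic $\gamma$, the breaks of $\eta=P_s\gamma$ are as follows.

* **(G1)** A plateau of level $\mu$ begins at a break from a high direction $w$ to a low one, which must be $sw$. This break disappears in $\eta$.
* **(G2)** If this plateau is bounded, its right end is not a break of $\gamma$. There $\eta$ has a new break from some $sz$ to $z<sz$, at which $h(\eta)=-\mu$. If the plateau is unbounded, then $x$ is low and $a=-\mu$.
* **(G3)** Every other break persists at the same time. Its cover is unchanged or multiplied by $s$, and keeps its multiplicity.

In particular, the directions of $\eta$ form a maximal chain of $[x',y']$. This chain depends only on $C$ and the relative order of the $f(t_i)$.

### The map $\Psi$

Fix a reduced word $y=s_1\cdots s_N$. Put $y_j=s_{j+1}\cdots s_N$, $x_0=x$ and $x_j=\min(x_{j-1},s_jx_{j-1})$. Then $x_j\le y_j$, so $x_N=\mathrm{id}$. Therefore $J=\{j:x_j=x_{j-1}\}$ has $n$ elements.

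For $\gamma\in\mathcal P(x,y)$ define
$$\gamma_0=\gamma,\qquad \gamma_j=P_{s_j}\gamma_{j-1},\qquad a_j=-\inf_{\mathbb R}h_{s_j}\circ\gamma_{j-1},\qquad \Psi(\gamma)=(a_j)_{j\in J}.$$
By Lemma 1, $\Psi:\mathcal P(x,y)\to\mathbb R^J$ is a bijection. Its inverse $a\mapsto\gamma_{\lambda,a}=\gamma_0$ is given by
$$\gamma_N(t)=t\lambda,\qquad \gamma_{j-1}(t)=\gamma_j(t)-\min\Big(a_j,\ \inf_{r\ge t}h_{s_j}(\gamma_j(r))\Big)\alpha_{s_j}, \tag{4}$$
where $a_j=+\infty$ for $j\notin J$. In particular,
$$\gamma_{R\lambda,Ra}(t)=R\,\gamma_{\lambda,a}(t)=\gamma_{\lambda,Ra}(Rt)\qquad(R>0). \tag{5}$$

For $t\gg0$, formula (4) gives
$$\gamma_j(t)=t\,x_j\lambda+q_j(a). \tag{6}$$
Here $q_N=0$, while $q_{j-1}=q_j-a_j\alpha_{s_j}$ for $j\in J$ and $q_{j-1}=s_jq_j$ for $j\notin J$. Each $q_j$ is linear in $a$ and independent of $\lambda$.

**Lemma 2.** *On the cone of $C$, the map $(t_1,\dots,t_n)\mapsto\Psi(\gamma)$ is continuous and piecewise linear. It has determinant $\pm b(C)$ on each of its finitely many full-dimensional pieces.*

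*Proof.* The parametrization (2), the transforms $P_s$, and the finite coordinates $a_j$ are Lipschitz for the uniform distance between paths. This gives continuity.

Consider a break $t_i$ from $w$ to $sw$. There $b_i=-h(w\lambda)$, so (3) gives
$$f(t_i)=h(p_{i-1})-\xi_i.$$
Thus replacing $\xi_i$ by $f(t_i)$, at any set of such breaks, is a triangular linear change of coordinates of determinant $\pm1$.

For generic $\gamma$, make this change at the breaks in (G1). For $\eta=P_s\gamma$, make it at the new breaks in (G2), and adjoin $a$ if it is finite. By (G1)–(G3), the map of Lemma 1 is a signed permutation in these coordinates. So in the $\xi$-coordinates it is linear of determinant $\pm1$ on each generic region. Induction on $N$ finishes the proof, since $\xi_i=b_it_i$. ∎

In particular, $\Psi$ restricts to a piecewise linear embedding of the compact space $\Delta[x,y]$.

## 3. The convexity theorem

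**Theorem 3.** *For every $s\in S$ and $t\in\mathbb R$, the function $(\lambda,a)\mapsto\kappa_s(\gamma_{\lambda,a}(t))$ is convex on $\Lambda\times\mathbb R^J$.*

We prove this for lower intervals with an integral Cartan matrix, and then remove the two restrictions.

### Step 1: $x=\mathrm{id}$ and all $A_{ss'}$ are integers

Here $J=\{1,\dots,N\}$.

First, $\gamma_j(t)$ is jointly continuous in $(\lambda,a,t)$, by descending induction on $j$. Indeed, each minimum in (4) is nondecreasing in $t$ and bounded above by its coordinate of $a$. So $\gamma_j(r)-r\lambda$ is bounded for $r\ge t$, locally uniformly in $(\lambda,a,t)$. Locally, the next infimum may therefore be taken over a bounded range of $r$.

Define a smooth version of (4) by
$$X_N(t)=t\lambda,\qquad X_{j-1}(t)=X_j(t)+\log\Big(e^{-a_j}+\int_t^\infty e^{-h_{s_j}(X_j(r))}\,dr\Big)\alpha_{s_j}.$$

**Claim 1.** *For fixed $\lambda$, the difference $X_j(t)-\gamma_j(t)$ is bounded uniformly in $(t,a)$.*

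The function $g=h_{s_j}\circ\gamma_j$ has at most $N+1$ pieces, and its last slope is positive. Its slopes have absolute values in $[c^{-1},c]$, for some $c$ independent of $a$. Put $g_*=\inf_{r\ge t}g(r)$. Then
$$c^{-1}e^{-g_*}\le\int_t^\infty e^{-g(r)}dr\le(N+1)\,c\,e^{-g_*}.$$
The lower bound comes from integrating to the right of a minimizer, and the upper bound from integrating piece by piece. Since $0\le\log(e^p+e^q)-\max(p,q)\le\log2$, Claim 1 follows by descending induction. So does the convergence of the integrals.

**Claim 2.** *There are finitely many distinct linear forms $\Theta_k$, and nonzero rational functions $C_k$ without poles on $\Lambda$, such that*
$$\exp\kappa_s(X_0(t))=\sum_kC_k(\lambda)\exp\Theta_k(t\lambda,a).$$

Write $X_j(t)=t\lambda+q_j(a)+\sum_{i\in S}\log\tau_{j,i}(t)\,\alpha_i$, and put $c_j=\exp\big(a_j-h_{s_j}(q_j(a))\big)$. Then $\tau_{N,i}=1$, and $\tau_{j-1,i}=\tau_{j,i}$ for $i\ne s_j$. For $s=s_j$,
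$$\tau_{j-1,s}(t)=\tau_{j,s}(t)\Big(1+c_j\int_t^\infty e^{-r\lambda_s}\prod_{i\in S}\tau_{j,i}(r)^{-A_{si}}\,dr\Big). \tag{7}$$
It suffices to show that the $\tau_{j,i}$ are polynomials in the quantities $c_k$ and $e^{-t\lambda_s}$, with coefficients rational in $\lambda$ and regular on $\Lambda$. We do this by expressing them as matrix coefficients.

Let $\mathfrak g$ be the real derived Kac–Moody algebra of the symmetric generalized Cartan matrix $A$, with Chevalley generators $E_i,F_i,H_i$. Let $V_i$ be its $i$-th fundamental module, with highest vector $v_i$. Grade $V_i$ by the root lattice, and let $v_i^*$ be the functional extracting the coefficient of $v_i$. We use two standard facts about tensor products of these modules [K, Chapters 9 and 10].

* Each $E_i$ acts locally nilpotently on the graded dual.
* A nonzero homogeneous vector killed by all $E_i$ generates an irreducible module. Up to a shift of grading, this module is determined by the eigenvalues of the $H_i$ on that vector.

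Consider the formal series
$$U(t)=\sum_{k\ge0}\ \sum_{i_1,\dots,i_k\in S}\frac{e^{-t(\lambda_{i_1}+\dots+\lambda_{i_k})}}{\prod_{l=1}^k(\lambda_{i_l}+\dots+\lambda_{i_k})}\,F_{i_k}\cdots F_{i_1}.$$
Degree by degree, it is the unique solution of
$$U'=-U\sum_ie^{-t\lambda_i}F_i,\qquad U(+\infty)=1.$$
By uniqueness, $U$ acts on a tensor product as $U\otimes U$.

Put $G_j=\exp(c_{j+1}E_{s_{j+1}})\cdots\exp(c_NE_{s_N})$. If $\psi$ lies in a graded dual, so does $\psi\circ G_j$. Hence
$$[\psi\,|\,v]_j:=(\psi\circ G_j)(U(t)v)$$
is a finite sum, and is a polynomial of the required kind. The bracket is multiplicative on tensor products. We prove by descending induction that
$$\tau_{j,i}=[v_i^*\,|\,v_i]_j. \tag{8}$$

This is clear for $j=N$. Assume it for $j$. Put $s=s_j$, $\tau=\tau_{j,s}$ and $\sigma=[v_s^*E_s\,|\,v_s]_j$. Since $F_iv_s=0$ for $i\ne s$, differentiation gives
$$\sigma'\tau-\sigma\tau'=-e^{-t\lambda_s}\,[v_s^*E_s\otimes v_s^*\,|\,\zeta]_j,\qquad \zeta=F_sv_s\otimes v_s-v_s\otimes F_sv_s.$$

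The vector $\zeta$ is killed by all $E_i$, and has $H_i$-eigenvalue $2\delta_{si}-A_{si}$. It therefore generates the same irreducible module as $\bigotimes_{i\ne s}v_i^{\otimes(-A_{si})}$. On this module, $v_s^*E_s\otimes v_s^*$ extracts the coefficient of $\zeta$. Consequently
$$\sigma'\tau-\sigma\tau'=-e^{-t\lambda_s}\prod_{i\ne s}\tau_{j,i}^{-A_{si}}. \tag{9}$$

As $t\to\infty$, we have $\tau\to1$ and $\sigma\to0$. Dividing (9) by $\tau^2$ and integrating shows that $\sigma/\tau$ is the integral in (7). Thus $\tau_{j-1,s}=\tau+c_j\sigma$.

On the other hand, $v_s^*\exp(c_jE_s)=v_s^*+c_jv_s^*E_s$, and $v_i^*\exp(c_jE_s)=v_i^*$ for $i\neq s$. This proves (8) for $j-1$, and hence Claim 2.

Now (5) and the two claims give
$$\kappa_s(\gamma_{\lambda,a}(t))=\lim_{R\to\infty}\frac1R\log\sum_kC_k(\lambda)e^{R\,\Theta_k(t\lambda,a)}=\max_k\Theta_k(t\lambda,a),$$
provided that all $C_k(\lambda)$ are nonzero and the numbers $\Theta_k(t\lambda,a)$ are distinct. Such triples $(\lambda,a,t)$ are dense. By continuity, the two outer expressions agree everywhere. For fixed $t$, the right side is convex in $(\lambda,a)$.

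### Step 2: $x=\mathrm{id}$ and $W$ is arbitrary

For each unordered pair $s\ne s'$, choose a symmetric matrix with entries in $\{0,1,2\}$ that has a positive eigenvector of eigenvalue $-A_{ss'}$. If $m=m_{ss'}$ is finite, take the adjacency matrix of the path with $m-1$ vertices, with eigenvector $(\sin(k\pi/m))_{k=1}^{m-1}$. If $m=\infty$, take the $1\times1$ matrix $(2)$.

Let each matrix act on its own factor in the tensor product of all the underlying spaces. This gives symmetric matrices $B_{ss'}$ on a single space $\mathbb R^I$, and a positive vector $d$ with $B_{ss'}d=-A_{ss'}d$ for all $s\ne s'$.

Define a matrix indexed by $\widetilde S=S\times I$ by
$$\widetilde A_{(s,i),(s,i')}=2\delta_{ii'},\qquad \widetilde A_{(s,i),(s',i')}=-(B_{ss'})_{ii'}\quad(s\ne s').$$
It is the Cartan matrix of a Coxeter system $(\widetilde W,\widetilde S)$ with labels in $\{2,3,\infty\}$, so Step 1 applies to it. Define a linear map $\iota:V\to\widetilde V$ by
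$$\iota\omega_s=\sum_id_i\omega_{(s,i)},\qquad \iota\alpha_s=\sum_id_i\alpha_{(s,i)}.$$
Then
$$h_{(s,i)}\circ\iota=d_ih_s,\qquad \kappa_{(s,i)}\circ\iota=d_i\kappa_s. \tag{10}$$

For fixed $s$, the generators $(s,i)$ commute, and their product $\widetilde s$ satisfies $\widetilde s\iota=\iota s$. Replace each letter $s_j$ of our word by the block $\widetilde s_j$. The new word is reduced. Indeed, $h_{(s_j,i)}(\iota y_j\lambda)=d_ih_{s_j}(y_j\lambda)>0$, and the other letters of the block do not change this value. So each letter, read from right to left, increases length.

Give the letter $(s_j,i)$ in block $j$ the coordinate $d_ia_j$, and call the resulting vector $\widetilde a$. The steps of (4) within one block do not interact. By (10), together they send $\iota\gamma_j$ to $\iota\gamma_{j-1}$. Hence
$$d_i\,\kappa_s(\gamma_{\lambda,a}(t))=\kappa_{(s,i)}(\gamma_{\iota\lambda,\widetilde a}(t)).$$
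Since $(\iota\lambda,\widetilde a)$ is linear in $(\lambda,a)$, Step 1 gives convexity.

### Step 3: $x$ is arbitrary

Fix $(\lambda,a)$, and take $T$ beyond all breaks of all the paths $\gamma_j$. Let $\gamma_j^T\in\mathcal P(\mathrm{id},y_j)$ follow $\gamma_j$ until time $T$ and then continue with velocity $\lambda$.

A Pitman transform depends only on the past, and $h_{s_j}(\lambda)>0$. Therefore $P_{s_j}\gamma_{j-1}^T=\gamma_j^T$. The coordinates of $\gamma_0^T$ for the interval $[\mathrm{id},y]$ are thus $a_j^T=-\inf_{r\le T}h_{s_j}(\gamma_{j-1}(r))$. By (6), for all large $T$,
$$a_j^T=\begin{cases}a_j,&j\in J,\\ -h_{s_j}\big(T\,x_{j-1}\lambda+q_{j-1}(a)\big),&j\notin J.\end{cases}$$

For fixed $T$, these expressions are linear in $(\lambda,a)$. A convexity inequality involves only three points $(\lambda,a)$, so we may choose one $T>t$ that is large enough for all three. Since $\gamma_0^T(t)=\gamma_{\lambda,a}(t)$, the inequality follows from Step 2. This proves Theorem 3. ∎

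## 4. Proof of Theorem A

**Part 1.** By (1), the slope of $t\mapsto\operatorname{ht}\gamma(t)$ strictly increases at every break. Hence the functions
$$\Phi_0(\lambda,a)=\operatorname{ht}\gamma_{\lambda,a}(0),\qquad \Phi_1(\lambda,a)=\operatorname{ht}\big(\gamma_{\lambda,a}(1)-x\lambda-q_0(a)\big)$$
are nonnegative. The first vanishes exactly when there is no break before $0$. The second vanishes exactly when there is no break after $1$. So
$$Q_\lambda=\{a:\Phi_0(\lambda,a)\le0,\ \Phi_1(\lambda,a)\le0\}. \tag{11}$$
This set is convex by Theorem 3. By Lemma 2 it is a finite union of polytopes and has positive volume. It is therefore a convex $n$-polytope.

**Part 2.** For $a\in Q$, let $v(a)$ be the direction of $\gamma_{\lambda,a}$ just after time $0$, and let $u(a)$ be its direction just before time $1$. These are the largest and smallest elements of the support of $\Psi^{-1}(a)$.

On $Q$ we have $\gamma_{\lambda,a}(0)=0$ and $\gamma_{\lambda,a}(1)=x\lambda+q_0(a)$. Thus
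$$\kappa_s(v(a)\lambda)=\lim_{t\downarrow0}\frac{\kappa_s(\gamma_{\lambda,a}(t))}t,\qquad -\kappa_s(u(a)\lambda)=\lim_{t\downarrow0}\frac{\kappa_s\big(\gamma_{\lambda,a}(1-t)-x\lambda-q_0(a)\big)}t.$$
By Theorem 3, both are convex functions on $Q$. They are therefore continuous on the relative interior of each face. They take finitely many values, so they are constant there.

Hence $u(a)$ and $v(a)$ are constant on the relative interior of each face. The set
$$Q[u,v]=\{a\in Q:u\le u(a),\ v(a)\le v\}$$
is thus a union of relative interiors of faces. Being closed, it is a union of faces.

**Part 3.** The point $x\in\Delta[x,y]$ is the path with a single break, at time $0$. By (5), multiplying $a$ by $R>0$ multiplies all break times by $R$. So $Q[x,x]=\{0\}$, and this is a vertex by Part 2.

The tangent cone $\mathbb R_{\ge0}Q$ corresponds to the paths with no negative break. Each of its rays contains exactly one path whose last break is at time $1$, and these paths form $\Delta(x,y]$. Radial projection to a cross-section $L$ is therefore a continuous bijection from $\Delta(x,y]$, and hence a homeomorphism.

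It sends $\Delta(x,z]$ onto $L_z=L\cap\mathbb R_{\ge0}Q[x,z]$. The set $Q[x,z]$ is a union of faces and is star-shaped about $0$. So its cone is a union of faces of $\mathbb R_{\ge0}Q$, as required.

**Part 4.** The simplex $0\le t_1\le\dots\le t_n\le1$ has volume $1/n!$, so the statement about measures follows from Lemma 2. The weight map is $\gamma\mapsto\gamma(1)=x\lambda+q_0(a)$, which is affine in $a$. Finally, (5), (11) and Theorem 3 show that $\{(\lambda,a):a\in Q_\lambda\}$ is a convex cone. Hence it is closed under addition. ∎

**Example.** Take $W=S_3$, $y=s_1s_2s_1$ and $\lambda=\omega_1+\omega_2$. For the non-lattice interval $[\mathrm{id},y]$, formulas (4) and (11) give the classical string polytope
$$0\le a_3\le1,\qquad a_3\le a_2\le1+a_3,\qquad0\le a_1\le1+a_2-2a_3.$$
In it, the subinterval $[s_1,y]$ is the nonconvex union of the facets $a_3=1$ and $a_1=1+a_2-2a_3$.

The construction for $[s_1,y]$ itself has $J=\{2,3\}$. It gives the quadrilateral $0\le a_3\le a_2\le\min(2,1+a_3)$, of area $3/2=D_{s_1,y}(\lambda)$.

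## 5. Lattice intervals

We show that all bending disappears when there are no long edges. We use the notation $s,h,\alpha,x',y'$ of Lemma 1, with $s=s_1$.

**Lemma 4.** *Suppose that $[x,y]$ has no long edge.*

1. *It contains no chain $z<sz\le z'<sz'$.*
2. *The interval $[x',y']$ has no long edge, and so it contains no such chain either.*

*Proof.* (1) A saturated chain from $sz$ to $z'$ contains a cover $u\lessdot v$ with $u$ high and $v$ low. Then $su<sv$ is a long edge, and $z\le su<sv\le sz'$. This argument applies to any interval without long edges.

(2) If $x$ is low, then $[x',y']\subseteq[x,y]$. Suppose that $x$ is high and that $u<v$ is a long edge in $[x',y']$. There are three cases.

* If $u$ is high, then $u\ge x$, so the edge lies in $[x,y]$.
* If $u$ and $v$ are low, then $su<sv$ is a long edge in $[x,y]$.
* If $u$ is low and $v$ is high, then $su$ and $sv$ differ by a reflection and $\ell(sv)>\ell(su)$. So $x\le su<sv<v\le y'<y$, contrary to (1).

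Each case is impossible. ∎

**Proposition 5.** *Suppose that $[x,y]$ has no long edge. Then there are linear maps $\varphi_w:\mathbb R^J\to V$, for $w\in[x,y]$, with the following property. For every maximal chain and every path $\gamma$ in its cone, the offsets in (3) are*
$$p_i=\varphi_{w_i}(\Psi(\gamma)).$$

We first note a consequence. By Lemma 2, the image of each chain cone has nonempty interior. So (3) implies that each cover $\epsilon=(w'\lessdot w)$, with root $\beta$ and multiplicity $b$, has a linear form $t_\epsilon$ such that
$$\varphi_w-\varphi_{w'}=b\,t_\epsilon\,\beta. \tag{12}$$
On the cone of *any* maximal chain containing $\epsilon$, the break time of $\epsilon$ is $t_\epsilon(\Psi(\gamma))$.

*Proof.* We use induction on $N$, allowing $x=y$. The case $N=0$ is trivial. By Lemma 4, maps $\varphi'_w$ exist for $[x',y']$, and they satisfy (12). Regard them as maps on $\mathbb R^J$. Put
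$$Z=\{z\in[x',y']:z<sz\le y'\},\qquad \theta_z=\tfrac12h\circ(\varphi'_z+\varphi'_{sz})\quad(z\in Z).$$

*The form $\theta_z$ does not depend on $z$.* Let $z\in Z$ and $x'\le w\lessdot z$. If $w$ were high, the chain $sw<w\le z<sz$ in $[x',y']$ would contradict Lemma 4. So $w$ is low, $sw\lessdot sz$, and $w\in Z$.

The covers $w\lessdot z$ and $sw\lessdot sz$ have roots $\beta\ne\alpha$ and $s\beta$. By (12), there are linear forms $c,c'$ with
$$\varphi'_z-\varphi'_w=c\,\beta,\qquad\varphi'_{sz}-\varphi'_{sw}=c'\,s\beta.$$
Modulo $\mathbb R\alpha$, we have $\varphi'_{sz}\equiv\varphi'_z$, $\varphi'_{sw}\equiv\varphi'_w$ and $s\beta\equiv\beta\not\equiv0$. Hence $c=c'$. Since $h(\beta+s\beta)=0$, we get $\theta_z=\theta_w$. Descending to $x'$ proves the assertion.

*Definition of $\varphi_w$.* If $x$ is low, then $Z=\varnothing$, since otherwise $z<sz\le y'<y$ would be a forbidden chain in $[x,y]$. In this case put $\theta=a_1$. If $x$ is high, let $\theta$ be the common form $\theta_z$, or $0$ if $Z$ is empty.

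For $z\in Z$, the difference $\varphi'_{sz}-\varphi'_z$ takes values in $\mathbb R\alpha$. Since $h(\alpha)=2$, this gives
$$\varphi'_{sz}-\theta\alpha=s\varphi'_z. \tag{13}$$
Every $w\in[x,y]$ has $w^-\in[x',y']$, so we may define
$$\varphi_w=\begin{cases}s\,\varphi'_{sw},&w\text{ high},\\ \varphi'_w-\theta\alpha,&w\text{ low}.\end{cases}$$

*Verification.* By continuity, it suffices to treat generic $\gamma$. Let $\eta=P_s\gamma$, and evaluate all linear maps at $\Psi(\gamma)$.

Where $m$ strictly decreases, $\gamma=s\eta$ and the direction $w$ of $\gamma$ is high. So the offset of $\gamma$ is $s\varphi'_{sw}=\varphi_w$.

On a plateau of level $\mu$ we have $\gamma=\eta+\mu\alpha$, and we claim that $\mu=-\theta$. If the plateau is unbounded, then $x$ is low and $-\mu=a_1=\theta$. If it is bounded, then by (G2) it ends at a time $t$ where $\eta$ breaks from $sz$ to $z$, with $z\in Z$. At that time
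$$\eta(t)=t\,sz\lambda+\varphi'_{sz}=t\,z\lambda+\varphi'_z.$$
Averaging and applying $h$ gives $-\mu=h(\eta(t))=\theta_z=\theta$.

So on a plateau, a piece of direction $w$ has offset $\varphi'_w-\theta\alpha$. If $w$ is low, this is $\varphi_w$ by definition. If $w$ is high, then $sw\in Z$, and it is $\varphi_w$ by (13). ∎

### Proof of Theorem B

**(1)⇒(2).** This is known. An interval containing a long edge has a subinterval isomorphic to the Bruhat order of $S_3$, which is not a lattice [Dy, Proposition 3.3]; see also [GG, Theorem 2.1].

**(2)⇒(3).** Fix a subinterval $[u,v]$ and a maximal chain $C$ through $u$ and $v$. The forms $t_\epsilon$ of (12), for the covers $\epsilon$ of $C$, recover the break times on the cone of $C$. Hence they are linear coordinates on $\mathbb R^J$.

Let $H$ be the affine subspace on which $t_\epsilon=0$ for the covers of $C$ in $[v,y]$, and $t_\epsilon=1$ for those in $[x,u]$. It has dimension $\ell(u,v)$.

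Every point of $\Delta[u,v]$ lies in the cone of a maximal chain that agrees with $C$ on $[x,u]$ and $[v,y]$, with exactly these break times. Hence $Q[u,v]\subseteq H$.

By Theorem A(2), $Q[u,v]$ is a union of faces, and it has dimension $\ell(u,v)$. So one of these faces $F$ has affine hull $H$. Then
$$F\subseteq Q[u,v]\subseteq Q\cap H=F,$$
and $Q[u,v]$ is a face.

Conversely, let $a$ lie in the relative interior of a face $F$. The support of $\Psi^{-1}(a)$ contains $u(a)$ and $v(a)$. So $a$ lies in the interior of the ball $Q[u(a),v(a)]$. This ball is a face, so it equals $F$.

Finally, $\Psi$ is injective, so $Q[u,v]\subseteq Q[u',v']$ if and only if $[u,v]\subseteq[u',v']$.

**(3)⇒(4).** The faces of $L$ correspond to the faces of $Q$ containing $Q[x,x]$. These are exactly the faces $Q[x,z]$.

**(4)⇒(1).** The faces of a polytope form a lattice. ∎
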